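\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\newtheorem*{convention}{Convention}

\newcommand{\fS}{\mathfrak S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fL}{\mathfrak L}
\newcommand{\g}{\mathfrak g}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hull}{hull}

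\title{Factor systems and hierarchically quasiconvex subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spriano proved that any finite family of quasiconvex subgroups of a hyperbolic group can be built into a hierarchically hyperbolic structure. We determine exactly which finite families of subgroups of an arbitrary hierarchically hyperbolic group (HHG) can be built into a structure with the same coarse median. The criterion holds for all Morse subgroups, and for all hierarchically quasiconvex subgroups of mapping class groups and of virtually compact special groups. It can fail for hierarchically quasiconvex subgroups in general. We also prove that every HHG has a structure with cobounded product regions, wedges and clean containers, and that some cocompactly cubulated group is not an HHG.
\end{abstract}

\tableofcontents

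\section{Introduction}

Behrstock, Hagen and Sisto defined hierarchically hyperbolic spaces and groups (HHSs and HHGs) in \cite{HHSI,HHSII}, as a common setting for mapping class groups and many cubical groups. An HHG structure describes a group \(G\) by its projections to hyperbolic spaces \(CU\), indexed by a set \(\fS\) of \emph{domains}. One group can carry many structures, and to study a subgroup it helps to have a structure in which that subgroup corresponds to a domain. This is the kind of input needed by the combination theorems of \cite{HHSII,BR,SprII}.

To be precise, call a subset \(Y\subseteq G\) a \emph{factor} with domain \(U\) if \(Y\) is hierarchically quasiconvex, its projections to the domains nested in \(U\) are uniformly coarsely onto, and its other projections are uniformly bounded. Up to finite Hausdorff distance, these are the standard subspaces \(\mathbf F_U\) of \cite[Section 5]{HHSII}.

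Spriano \cite{SprI} showed that if \(G\) is hyperbolic, then the members of any finite family of infinite quasiconvex subgroups are factors of one HHG structure. Beyond hyperbolic groups, the closest results that we know of assume almost malnormality. Hierarchically hyperbolically embedded subgroups are added to a structure in \cite{HHSAsdim,SprII}, and Abbott, Behrstock and Russell \cite{ABR} add the cosets of any hyperbolically embedded family. By \cite{RST}, such families are the almost malnormal families of Morse subgroups.

The notion of convexity proper to an HHG is hierarchical quasiconvexity. It is much weaker than the Morse property, and it does not imply finite height, on which Spriano's proof rests. So one is led to ask whether every hierarchically quasiconvex subgroup is a factor of some structure. We show that there is exactly one obstruction to doing this without changing the coarse median.

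A hierarchically quasiconvex subgroup \(H\) comes with a gate map \(\g_H\colon G\to H\). We call \(H\) \emph{gate-finite} if there are subgroups \(K_1,\dots,K_m\le H\) and a constant \(R\) such that, for each \(g\in G\), the set \(\g_H(gH)\) is within Hausdorff distance \(R\) of a coset \(hK_j\) with \(h\in H\).

\begin{mainthm}[\ref{thm:main}]\label{A}
Let \((G,\fS)\) be an HHG and let \(\F\) be a finite family of infinite subgroups. The following are equivalent.
\begin{enumerate}
\item There is an HHG structure on \(G\), with the same coarse median as \(\fS\), in which every member of \(\F\) is a factor.
\item Every member of \(\F\) is hierarchically quasiconvex and gate-finite.
\end{enumerate}
\end{mainthm}

Theorem \ref{thm:main} contains a third condition, on limit sets, which is easy to check. In the main examples it is automatic.

\begin{mainthm}[\ref{cor:examples}]\label{B}
The conditions of Theorem \ref{A} hold in each of the following cases.
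\begin{enumerate}
\item \(G\) is any HHG and the members of \(\F\) are Morse.
\item \(G\) is the mapping class group of a finite-type surface, with its standard structure, and the members of \(\F\) are hierarchically quasiconvex.
\item \(G\) is virtually compact special, with its cubical structure, and the members of \(\F\) are hierarchically quasiconvex.
\end{enumerate}
\end{mainthm}

For hyperbolic \(G\), the first case is Spriano's theorem.

Our main tool is a notion of \emph{factor system} in an arbitrary HHS. It is modelled on the factor systems of \cite{HHSI} in cube complexes and of \cite{SprI} in hyperbolic graphs. As in those papers and in \cite{ABD}, the new hyperbolic spaces arise by coning off smaller factors. We use the construction twice. The first time, we apply it to the family of all orthogonal complements, an idea that comes from work of Hagen and Susse on cube complexes \cite{HS}. Together with a theorem of Petyt and Spriano on unbounded domains \cite{PS}, this shows that three common extra hypotheses on HHGs can always be arranged.

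\begin{mainthm}[\ref{thm:regular}]\label{C}
Every HHG has an HHG structure with the same coarse median that has cobounded product regions, wedges and clean containers.
\end{mainthm}

Finally, gate-finiteness cannot be dropped, even if the coarse median is allowed to change. The example is an anti-torus of Wise \cite{Wise}. Shepherd \cite{She} used anti-tori to build cubulations without factor systems, and the group \(\Gamma\) below is his. He left open whether it is an HHG.

\begin{mainthm}[\ref{thm:antitorus}]\label{D}
Let \(Q\) act freely and cocompactly on a product of two trees, preserving the factors, and let \(\alpha,\beta\in Q\) form an anti-torus.
\begin{enumerate}
\item The subgroup \(\langle\alpha\rangle\) is hierarchically quasiconvex in the product structure, but is not a factor of any HHG structure on \(Q\).
\item The cocompactly cubulated group \(\Gamma=\langle Q,t\mid t\alpha t^{-1}=\alpha\rangle\) is not an HHG.
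\end{enumerate}
\end{mainthm}

Thus the question whether all cocompactly cubulated groups are HHGs, \cite[Question A]{HHSII}, has a negative answer. We do not decide whether \(\Gamma\) has a non-equivariant HHS structure.

\subsection*{Outline}
Section \ref{sec:tools} collects background and three elementary lemmas. In Section \ref{sec:fs} we define factor systems and show that they give HHS structures. Section \ref{sec:obtain} proves Theorem \ref{C}, Section \ref{sec:groups} proves Theorems \ref{A} and \ref{B}, and Section \ref{sec:anti} proves Theorem \ref{D}.

\section{Introductory tools}\label{sec:tools}

\begin{convention}
A constant is \emph{uniform} if it depends only on the structures and constants already fixed, and not on the points or domains under discussion. \emph{Near} means within uniform distance, and \emph{large} means greater than a suitable uniform constant. We write \(A\approx B\) if the Hausdorff distance is uniformly bounded. We write \(A\precsim B\) if \(A\subseteq N_R(B)\) for some \(R\), not necessarily uniform.
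\end{convention}

\subsection{Hyperbolic spaces}

For a nonempty subset \(A\) of a geodesic hyperbolic space, let \(p_A(x)\) be the set of points of \(A\) within \(d(x,A)+1\) of \(x\). The following facts about uniformly quasiconvex sets \(A,B\) are standard. The constant \(C\) is uniform.
\begin{itemize}
\item[(H1)] The map \(p_A\) is uniformly coarsely Lipschitz. It sends a geodesic from \(x\) to \(y\) near a geodesic from \(p_A(x)\) to \(p_A(y)\). If \(A\approx B\) then \(p_A\approx p_B\), and if \(B\subseteq A\) then \(p_Bp_A\approx p_B\).
\item[(H2)] The set \(p_A(B)\) is uniformly quasiconvex and lies within \(d(A,B)+C\) of \(B\). The map \(p_Ap_B\) moves its points at most \(C\). If its diameter is large, then \(d(A,B)\le C\).
\item[(H3)] A geodesic from \(x\) to \(y\) meets \(N_s(A)\) in a set of diameter at most \(d(p_A(x),p_A(y))+2s+C\).
\end{itemize}

\begin{prop}[{\cite[Proposition 3.1]{Bow}}]\label{guess}
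Suppose that each pair of vertices \(x,y\) of a connected graph lies in a given connected subgraph \(I(x,y)\). Suppose that \(\diam I(x,y)\le h\) when \(d(x,y)\le1\), and that \(I(x,y)\subseteq N_h(I(x,z)\cup I(z,y))\) for all \(x,y,z\). Then the graph is hyperbolic and \(I(x,y)\) is Hausdorff close to every geodesic from \(x\) to \(y\), with constants depending only on \(h\).
\end{prop}

\subsection{Hierarchically hyperbolic spaces and groups}

We use the following form of the axioms; see \cite[Definition 1.1, Remark 1.3, Proposition 1.11]{HHSII}. An \emph{HHS structure} with constant \(E\) on an \((E,E)\)--quasigeodesic space \(X\) is a set \(\fS\), with an \(E\)--hyperbolic space \(CU\) for each \(U\in\fS\), satisfying the following.
\begin{enumerate}
\item \textbf{Projections.} There are \(E\)--coarsely onto, \((E,E)\)--coarsely Lipschitz coarse maps \(\pi_U\colon X\to CU\). We put \(d_U(x,y)=\diam(\pi_U(x)\cup\pi_U(y))\).
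\item \textbf{Relations.} There is a partial order \(\nest\), with a greatest element and chains of length at most \(E\). We write \(\pnest\) for proper nesting. There is a symmetric relation \(\perp\), which never holds between comparable domains, and \(V\nest W\perp U\) implies \(V\perp U\). The remaining pairs are \emph{transverse}, written \(\pitchfork\). If \(V\pnest W\) or \(V\pitchfork W\), a nonempty set \(\rho^V_W\subseteq CW\) of diameter at most \(E\) is defined.
\item \textbf{Containers.} If \(U\nest W\), then the domains \(V\nest W\) with \(V\perp U\), if any, are all nested in a single domain \(T\pnest W\).
\item \textbf{Consistency.} If \(V\pitchfork W\) and \(x\in X\), then \(d(\pi_W(x),\rho^V_W)\le E\) or \(d(\pi_V(x),\rho^W_V)\le E\). If \(U\nest V\), then \(d(\rho^U_W,\rho^V_W)\le E\) whenever both are defined.
\item \textbf{Bounded geodesic image.} If \(V\pnest W\) and \(d_V(x,y)\ge E\), then each geodesic from \(\pi_W(x)\) to \(\pi_W(y)\) meets \(N_E(\rho^V_W)\).
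\item \textbf{Large links.} Given \(W,x,y\), put \(M=Ed_W(x,y)+E\). There are at most \(M\) domains \(T_i\pnest W\), with \(d(\pi_W(x),\rho^{T_i}_W)\le M\), such that each \(V\pnest W\) with \(d_V(x,y)\ge E\) is nested in some \(T_i\).
\item \textbf{Partial realization.} Given pairwise orthogonal \(U_i\) and points \(p_i\in CU_i\), there is \(x\) with \(d(\pi_{U_i}(x),p_i)\le E\), and with \(d(\pi_W(x),\rho^{U_i}_W)\le E\) whenever this is defined.
\item \textbf{Uniqueness.} The distance \(d(x,y)\) is bounded in terms of \(\sup_Ud_U(x,y)\).
\end{enumerate}
The structure has \emph{clean containers} if one can take \(T\perp U\) in (3). It has \emph{wedges} if any two domains with a common lower bound have a greatest one.

We need the following facts from \cite[Sections 2--5 and 7]{HHSII}.
\begin{itemize}
\item[(S1)] Pairwise orthogonal sets have at most \(N\) elements, for a uniform \(N\). If \(U\perp V\), then \(\rho^U_W\approx\rho^V_W\) whenever both are defined, by partial realization.
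\item[(S2)] By the distance formula, there is \(L_0\) such that, for all \(x,y\), only finitely many \(U\) have \(d_U(x,y)\ge L_0\).
\item[(S3)] \emph{Realization.} A uniformly consistent tuple \((b_U)\), with \(b_U\subseteq CU\), is near the tuple of projections of a point. Consistency is a condition on non-orthogonal pairs \(V,W\). It holds for a pair if both entries are projections of the same point, or if \(b_W\) is near \(\rho^V_W\), or if \(CV\) or \(CW\) is uniformly bounded.
\item[(S4)] There is a symmetric, coarsely Lipschitz \emph{coarse median} \(m\colon X^3\to X\) that projects near the centre of the corresponding triangle in every \(CU\). This determines \(m\) up to bounded error. The \emph{interval} \([x,y]=m(x,y,X)\) projects uniformly Hausdorff close to a geodesic from \(\pi_U(x)\) to \(\pi_U(y)\).
\item[(S5)] A nonempty set \(Y\) is \emph{\(\kappa\)--hierarchically quasiconvex} (HQC) if all \(\pi_U(Y)\) are \(\kappa(0)\)--quasiconvex, and \(d(x,Y)\le\kappa(s)\) whenever \(d(\pi_U(x),\pi_U(Y))\le s\) for all \(U\). It then has a \emph{gate} \(\g_Y\colon X\to Y\), with \(\pi_U(\g_Y(x))\approx p_{\pi_U(Y)}(\pi_U(x))\).
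\item[(S6)] After increasing \(E\), the \emph{product region}
\[\bP_U=\{x\mid d(\pi_W(x),\rho^U_W)\le E\text{ whenever }\rho^U_W\text{ is defined}\}\]
is uniformly HQC, and \(\pi_V(\bP_U)\approx CV\) if \(V\nest U\) or \(V\perp U\). It is quasi-isometric to a product of two geodesic spaces, which record these two kinds of coordinates.
\end{itemize}
If \(Y,Y'\) are HQC, then so is \(\g_Y(Y')\), with controlled gauge. Indeed, by (H2) and uniqueness, a point \(x\) whose projections are close to those of \(\g_Y(Y')\) is close to \(\g_Y\g_{Y'}(x)\).

Two structures have \emph{the same coarse median} if their medians are a bounded distance apart. A set \(Y\) is HQC if and only if \(m(Y,Y,X)\precsim Y\) \cite[Proposition 5.11]{RST}, so two such structures have the same HQC sets. Their gates \(\g_Y,\g'_Y\) are also a bounded distance apart, since both \(\g_Y(x)\) and \(\g'_Y(x)\) are near \(m(x,\g_Y(x),\g'_Y(x))\).

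An \emph{HHG structure} is an HHS structure on a finitely generated group \(G\) with a word metric, together with a cofinite action of \(G\) on \(\fS\) that preserves the relations, and isometries \(g\colon CU\to C(gU)\) compatible with multiplication. We require \(g\pi_U(x)=\pi_{gU}(gx)\) and \(g\rho^U_V=\rho^{gU}_{gV}\); see \cite[Section 2.1]{DHScorr}. Stabilizers are denoted by subscripts. For a subgroup \(K\), let \(\supp K\) be the set of \(U\) with \(\pi_U(K)\) unbounded.

\begin{thm}[{\cite[Theorem 5.1]{PS}}]\label{eyries}
Let \(K\) be any subgroup of an HHG. The maximal elements of \(\supp K\), called the \emph{eyries} of \(K\), form a finite, \(K\)--invariant, pairwise orthogonal set.
\end{thm}

For a subgroup \(K\), we have \(Y\precsim K\) if and only if \(Y\) lies in finitely many cosets \(Kg\). Hence \(Y\precsim H\) and \(Y\precsim K\) together imply \(Y\precsim H\cap K\). We use this without comment.

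\begin{convention}
We assume that \(X\) is unbounded and that every bounded \(CU\) has diameter at most \(E\). For an infinite HHG this holds, after increasing \(E\), by cofiniteness. Let \(\fU\) be the set of \(U\) with \(CU\) unbounded; it is nonempty by uniqueness. Only these domains matter when estimating projections. For \(\U\subseteq\fU\), let \(\U^\perp\) be the set of \(V\in\fU\) orthogonal to all of \(\U\), and write \(U^\perp=\{U\}^\perp\). Two points \emph{agree on} \(\U\) if their projections to each \(V\in\U\) are near each other. They \emph{agree off} \(\U\) if they agree on \(\fU-\U\).
\end{convention}

\subsection{Overlaps, splicing and chains}

\begin{lemma}[Overlap]\label{overlap}
For each \(s\) there is \(L\) with the following property. Let \(Y,Y'\subseteq X\) have \(s\)--quasiconvex projections, and suppose that \(\diam p_{\pi_U(Y)}(\pi_U(Y'))\ge L\). Then \(d(\pi_W(Y),\pi_W(Y'))\le L\) for every \(W\not\perp U\). If \(\rho^U_W\) is defined, it is within \(L\) of \(\pi_W(Y)\).
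\end{lemma}
\begin{proof}
By (H2) there are \(y_1,y_2\in Y\) and \(y_1',y_2'\in Y'\) with \(d_U(y_i,y_i')\) uniformly bounded and \(d_U(y_1,y_2)\) as large as we wish. This settles \(W=U\). If \(W\pnest U\), then for some \(i\) a geodesic from \(\pi_U(y_i)\) to \(\pi_U(y_i')\) misses \(N_E(\rho^W_U)\), so \(d_W(y_i,y_i')\le E\).

If \(U\pnest W\), then bounded geodesic image and quasiconvexity put \(\rho^U_W\) near \(\pi_W(Y)\). If \(U\pitchfork W\), then some \(\pi_U(y_i)\) is far from \(\rho^W_U\), so \(\pi_W(y_i)\) is near \(\rho^U_W\). In these two cases the same argument applies to \(Y'\).
\end{proof}

\begin{lemma}[Splicing]\label{splice}
Let \(\U_1,\dots,\U_k\subseteq\fU\) be nonempty, with \(\U_j\subseteq\U_i^\perp\) for \(i\ne j\). Let \(x_i\) be points such that \(\pi_W(x_i)\) is near \(\rho^U_W\) whenever \(U\in\U_i\), \(W\in\fU-\U_i\) and \(\rho^U_W\) is defined. Then for each \(y\) there is a point that agrees with each \(x_i\) off \(\U_i^\perp\), and with \(y\) on \(\bigcap_i\U_i^\perp\).
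\end{lemma}
\begin{proof}
Let \(V\in\U_i^\perp\) and \(W\in\fU-\U_i^\perp\) be non-orthogonal. Then \(W\not\nest V\), so \(\rho^V_W\) is defined. Choose \(U\in\U_i\) with \(U\not\perp W\). Since \(V\not\perp W\), we have \(W\notin\U_i\) and \(W\not\nest U\). So (S1) gives
\begin{equation}\label{eq:splice}
\pi_W(x_i)\approx\rho^U_W\approx\rho^V_W.
\end{equation}
Put \(z_0=y\). By \eqref{eq:splice} and (S3), we can successively choose \(z_i\) agreeing with \(z_{i-1}\) on \(\U_i^\perp\) and with \(x_i\) off \(\U_i^\perp\). There are \(k\le N\) steps.

To see that \(z_k\) works, we must check that \(x_i\) and \(x_j\) agree at every \(W\notin\U_i^\perp\cup\U_j^\perp\), for \(i\ne j\). Choose \(U\in\U_i\) and \(V\in\U_j\) not orthogonal to \(W\). Then \eqref{eq:splice}, for \(i\) and for \(j\), gives \(\pi_W(x_i)\approx\rho^V_W\approx\pi_W(x_j)\).
\end{proof}

\begin{lemma}[Chains]\label{chains}
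For pairwise orthogonal sets \(\mathcal T,\mathcal T'\) of domains, write \(\mathcal T\nest\mathcal T'\) if each element of \(\mathcal T\) is nested in an element of \(\mathcal T'\). Chains for this relation have uniformly bounded length.
\end{lemma}
\begin{proof}
Give a domain of height \(h\) in \((\fS,\nest)\) the weight \((N+1)^h\). A domain outweighs any \(N\) domains properly nested in it. So total weight is a bounded integer that strictly increases along a chain.
\end{proof}

\section{Hierarchical structures from factor systems}\label{sec:fs}

\subsection{Factor systems}

Parallel copies of a subspace should give the same domain. We therefore record only the unbounded projections of a subspace.

\begin{Def}[Profile, model]
A \emph{profile} is a family \(a=(a_V)_{V\in\fU}\) of subsets \(a_V\subseteq CV\), each empty or unbounded. Its \emph{support} is \(\supp a=\{V\mid a_V\neq\emptyset\}\). We write \(a\le b\) if \(a_V\subseteq b_V\) for all \(V\). A set \(\cO\subseteq\fU\) is identified with the profile equal to \(CV\) for \(V\in\cO\) and empty elsewhere. We put \(0=\emptyset\) and \(a^\perp=(\supp a)^\perp\).

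A \emph{\((q,\kappa)\)--model} for \(a\) is a \(\kappa\)--HQC set \(Y\) such that \(\pi_V(Y)\) is within Hausdorff distance \(q\) of \(a_V\) for \(V\in\supp a\), and has diameter at most \(q\) for all other \(V\).
\end{Def}

A factor with domain \(U\) is a model for \(\{V\in\fU\mid V\nest U\}\). If \(Y,Y'\) are models for profiles \(a\le b\), then \(Y\precsim Y'\) by (S5). The constant depends only on the constants of the models and on \(d(Y,Y')\).

\begin{Def}[Factor system]
A set \(\fL\) of profiles is a \emph{factor system} if there are \(q,\kappa,n\) such that:
\begin{itemize}
\item[(F1)] each \(a\in\fL\) has a \((q,\kappa)\)--model;
\item[(F2)] \(\U^\perp\in\fL\) for every \(\U\subseteq\fU\), so in particular \(0,\fU\in\fL\);
\item[(F3)] any \(a,b\in\fL\) have a greatest lower bound \(a\wedge b\) in \(\fL\), and for \(V\in\supp a\cap\supp b\) the set \(p_{a_V}(b_V)\) has diameter at most \(q\) or lies in \(N_q((a\wedge b)_V)\);
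\item[(F4)] chains in \(\fL\) have length at most \(n\).
\end{itemize}
\end{Def}

\begin{convention}
For the rest of this section, fix a factor system \(\fL\). For each \(a\in\fL\), fix a \((q,\kappa)\)--model \(F_a\), with gate \(\g_a\).
\end{convention}

We say that \(b\in\fL\) \emph{\(s\)--carries} a pair \((x,y)\) if, for every \(V\in\fU\), either \(d_V(x,y)\le s\) or \(\pi_V(x)\cup\pi_V(y)\subseteq N_s(b_V)\). We omit \(s\) when it is uniform.

\begin{lemma}\label{improve}
There is a uniform \(s_0\) such that, if \(b\) \(s\)--carries \((x,y)\), then \(b\) \(s_0\)--carries a pair \((x_1,y_1)\) with \(d(x,x_1)\) and \(d(y,y_1)\) bounded in terms of \(s\).
\end{lemma}
\begin{proof}
Put \(x_1=m(x,y,\g_bx)\) and \(y_1=m(x,y,\g_by)\). In \(CV\), both lie near the projection of \(\pi_V(F_b)\) to a geodesic from \(\pi_V(x)\) to \(\pi_V(y)\). By (H1) and (H2), this projection is uniformly bounded or lies near \(b_V\). This gives \(s_0\), independently of \(s\).

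If \(d_V(x,y)\le s\), then \(d_V(x,x_1)\) is bounded in terms of \(s\). Otherwise \(\pi_V(x)\subseteq N_s(b_V)\), so \(d_V(x,\g_bx)\), and hence \(d_V(x,x_1)\), is bounded in terms of \(s\). Now use uniqueness. The same argument applies to \(y\).
\end{proof}

\subsection{The new structure}

The new index set is \(\fT=\fL-\{0\}\). Nesting is \(\le\), and \(a\perp b\) means \(a\le b^\perp\).

\begin{Def}[Cone-off]
Fix \(r\). For \(a\in\fT\), let \(Ca\) be the graph with vertex set \(X\) and the following edges. Points \(x,y\) are adjacent if there is \(b<a\) in \(\fL\) such that, for every \(V\in\supp a\), the set \(p_{a_V}(\pi_V(x)\cup\pi_V(y))\) has diameter at most \(r\) or lies in \(N_r(b_V)\). We call such a \(b\) a \emph{label} of the edge. Let \(d_a\) be the graph metric, and let \(\pi_a\colon X\to Ca\) be the inclusion of the vertices.
\end{Def}

We choose \(r\) uniform and so large that the following hold.
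\begin{itemize}
\item[(C1)] If \(d(x,y)\le2E\), then \(d_a(x,y)\le1\). So \(Ca\) is connected and \(\pi_a\) is uniformly coarsely Lipschitz.
\item[(C2)] If \(0\neq c\le a\), then \(d_c(x,\g_ax)\le1\).
\item[(C3)] If \(b\) \(s_0\)--carries \((x,y)\) and \(a\not\le b\), then \(d_a(x,y)\le1\).
\end{itemize}
For (C1) and (C2), use (H1) and the label \(0\). For (C3), use (H1), (F3) and the label \(a\wedge b\). The definition also gives:
\begin{itemize}
\item[(C4)] If \(b\) labels an edge \(xy\) of \(Ca\), then \(b\) carries \((\g_ax,\g_ay)\).
\end{itemize}
Lemma \ref{improve}, (C1) and (C3) combine to give our basic estimate.

\begin{lemma}[Carried pairs are close]\label{cone}
If \(b\) \(s\)--carries \((x,y)\) and \(a\not\le b\), then \(d_a(x,y)\) is bounded in terms of \(s\).\qed
\end{lemma}

\begin{prop}[Hyperbolicity]\label{hyp}
The graphs \(Ca\) are uniformly hyperbolic, and \(\pi_a([x,y])\) is uniformly Hausdorff close to each geodesic of \(Ca\) from \(x\) to \(y\).
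\end{prop}
\begin{proof}
Since \(m\) is coarsely Lipschitz, a uniform neighbourhood \(I(x,y)\) of \(\pi_a([x,y])\) is connected and contains \(x,y\). We check the two conditions of Proposition \ref{guess}.

Let \(b\) label an edge \(xy\), or let \(x=y\) and \(b=0\). Let \(w\in[x,y]\). By (H1), (C4) and quasiconvexity of the sets \(b_V\), the profile \(b\) carries \((\g_ax,\g_aw)\). So \(d_a(x,w)\) is uniformly bounded, by (C2) and Lemma \ref{cone}.

Now let \(x,y,z\) be arbitrary and let \(w\in[x,y]\). Put
\[u=m(x,z,w)\in[x,z],\qquad v=m(z,y,w)\in[z,y],\qquad o=m(x,y,z).\]
In each \(CV\), according to the side of \(o\) on which \(w\) falls, we have
\[\text{either}\quad w\approx u\text{ and }v\approx o,\qquad\text{or}\quad w\approx v\text{ and }u\approx o.\]
By (H1), the same alternative holds for the images \(\bar w,\bar u,\bar v,\bar o\) under \(\g_a\). If no \(d_W(\bar w,\bar v)\) is large, then \(0\) carries \((\bar w,\bar v)\), and \(d_a(w,v)\) is uniformly bounded.

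Suppose instead that \(d_W(\bar w,\bar v)\) is large. Then \(W\in\supp a\), and the first alternative holds in \(CW\). So the intervals \([\bar w,\bar v]\) and \([\bar u,\bar o]\) have large overlap there. Whenever \(d_V(\bar w,\bar u)\) is large, the second alternative holds in \(CV\), so these intervals project far apart in \(CV\). Lemma \ref{overlap} forces \(V\perp W\). Hence \(W^\perp\) carries \((\bar w,\bar u)\). As \(a\not\le W^\perp\), Lemma \ref{cone} and (C2) bound \(d_a(w,u)\).
\end{proof}

For \(a,b\in\fT\), we have to define \(\rho^b_a\) exactly when \(a\not\le b\) and \(a\not\le b^\perp\). We let it be the image under \(\pi_a\) of the union of all \((q,\kappa)\)--models for \(b\).

\begin{lemma}[Bounded projections]\label{rho}
Let \(0\ne c\le b\), and let \(x\) lie in a \((q,\kappa)\)--model \(F\) for \(c\). Then \(c^\perp\) carries \((x,\g_bx)\). Moreover, if \(\rho^b_a\) and \(\rho^c_a\) are defined, their union is uniformly bounded.
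\end{lemma}
\begin{proof}
On \(\supp c\) the points \(x\) and \(\g_bx\) agree, because \(c\le b\). Suppose \(V\notin\supp c\) is not orthogonal to some \(U\in\supp c\). Then \(\pi_V(F)\) is uniformly bounded, and it is near \(\pi_V(F_b)\) by Lemma \ref{overlap} applied at \(U\). So the two points agree at \(V\) as well. This proves the first claim.

Since \(a\not\le c^\perp\), Lemma \ref{cone} puts every point of \(\rho^c_a\) near \(\pi_a(F_b)\). The case \(c=b\) does the same for \(\rho^b_a\). Finally, \(\pi_a(F_b)\) is uniformly bounded, because \(b\) carries every pair in \(F_b\) and \(a\not\le b\).
\end{proof}

\begin{lemma}[Bounded geodesic image]\label{bgi}
There is a uniform \(E'\) such that, if \(\rho^b_a\) is defined and \(d_b(x,y)\ge E'\), then every geodesic of \(Ca\) from \(x\) to \(y\) meets \(N_{E'}(\rho^b_a)\).
\end{lemma}
\begin{proof}
Let \(L\) be given by Lemma \ref{overlap} for \(F_b\) and \([x,y]\), and put
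\[\W=\{W\in\fU\mid d(\pi_W(F_b),\pi_W([x,y]))>L\}.\]
By that lemma, every \(V\) with \(d_V(\g_bx,\g_by)\) large lies in \(\W^\perp\). So \(\W^\perp\) carries \((\g_bx,\g_by)\). If \(d_b(x,y)\) is large, then (C2) and Lemma \ref{cone} give \(b\le\W^\perp\), that is, \(\W\subseteq b^\perp\).

By (H2), the point \(z=m(x,y,\g_bx)\) agrees with \(\g_bx\) off \(\W\). Hence \(b^\perp\) carries \((z,\g_bx)\), and \(\pi_a(z)\) is near \(\rho^b_a\). As \(z\in[x,y]\), Proposition \ref{hyp} finishes the proof.
\end{proof}

\paragraph*{Verifying the axioms.}

\begin{thm}\label{thm:fs}
The graphs \(Ca\), for \(a\in\fT\), form an HHS structure on \(X\) with wedges, clean containers and the same coarse median as \(\fS\). Every model for \(a\in\fT\) is a factor with domain \(a\). If \((G,\fS)\) is an HHG and \(\fL\) is \(G\)--invariant with finitely many orbits, then \((G,\fT)\) is an HHG.
\end{thm}
\begin{proof}
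Axioms (1) and (2) follow from (C1), (F4), Proposition \ref{hyp} and Lemma \ref{rho}. Wedges are given by (F3), and \(a\wedge b^\perp\) is a clean container for \(b\) in \(a\). Lemma \ref{bgi} contains axiom (5).

\emph{Consistency.} Let \(a\pitchfork b\) and \(x\in X\). Note that \(\pi_b(\g_ax)\in\rho^a_b\). If \(d_b(x,\g_ax)<E'\), we are done. Otherwise Lemma \ref{bgi} and (C2) put \(\pi_a(x)\) within \(E'+1\) of \(\rho^b_a\). The second part of the axiom is in Lemma \ref{rho}.

\emph{Large links.} Let \(x=x_0,\dots,x_k=y\) be a geodesic of \(Ca\), with labels \(b_1,\dots,b_k\). Let \(0\neq c<a\), with \(d_c(x,y)\) large. The part of the geodesic in \(N_{E'+1}(\rho^c_a)\) lies in a subpath of uniformly bounded length. By Lemma \ref{bgi}, each of the two remaining subpaths has endpoints \(E'\)--close in \(Cc\). Hence some \(d_c(x_{i-1},x_i)\) is large. By (C2), so is \(d_c(\g_ax_{i-1},\g_ax_i)\). Now (C4) and Lemma \ref{cone} give \(c\le b_i\).

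The required domains are the labels \(b_i\) that arise in this way. For each of them, \(\rho^{b_i}_a\approx\rho^c_a\) is near the geodesic, which gives the bound on its distance from \(x\).

\emph{Partial realization.} Let \(a_1,\dots,a_k\) be pairwise orthogonal. By (C2), we may assume that the given point of \(Ca_i\) is a vertex \(x_i\in F_{a_i}\). Lemma \ref{overlap}, with \(Y=Y'=F_{a_i}\), shows that Lemma \ref{splice} applies to the \(x_i\) and the sets \(\U_i=\supp a_i\). We obtain \(x\) such that \(a_i^\perp\) carries \((x,x_i)\) for each \(i\). So \(d_c(x,x_i)\) is uniformly bounded for all \(c\not\perp a_i\). This covers \(c=a_i\), and also every \(c\) for which \(\rho^{a_i}_c\) is defined.

\emph{Uniqueness.} Suppose \(d_c(x,y)\le M\) for all \(c\in\fT\). By induction on the height of \(a\in\fL\), we bound \(\sup_Vd_V(\g_ax,\g_ay)\) in terms of \(M\) and that height. For \(a=0\) the bound is \(q\).

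For \(a\ne0\), take a path \(x_0,\dots,x_k\) from \(x\) to \(y\) in \(Ca\), with \(k\le M\) and labels \(b_i\). Let \(\gamma\) be a geodesic of \(CV\) from \(\pi_V(\g_ax)\) to \(\pi_V(\g_ay)\). By (C4) and thinness of polygons, \(\gamma\) is covered by the \(s\)--neighbourhoods of the sets \(\pi_V(\g_ax_i)\) and \((b_i)_V\), where \(s\) depends only on \(M\). By (H3) and (H1), the part of \(\gamma\) in \(N_s((b_i)_V)\) has diameter at most \(d_V(\g_{b_i}x,\g_{b_i}y)+2s\) plus a uniform constant. This is bounded by induction, so the length of \(\gamma\) is bounded. The case \(a=\fU\), together with (F4) and uniqueness in \(\fS\), bounds \(d(x,y)\).

This proves that \(\fT\) is an HHS structure. The point \(m(x,y,z)\) lies in all three intervals between \(x,y,z\). By Proposition \ref{hyp}, it projects near the centre of the triangle in each \(Ca\). So the medians agree, and \(F_a\) is HQC for \(\fT\). Its image in \(Cc\) is uniformly dense if \(c\le a\), by (C2), and uniformly bounded otherwise, by Lemma \ref{cone}. Any other model for \(a\) is at finite Hausdorff distance from \(F_a\).

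Finally, once the constants are fixed, \(Ca\), \(\pi_a\) and \(\rho^b_a\) involve no choices. In the group case they are therefore equivariant under left multiplication.
\end{proof}

\section{How to obtain a first factor system}\label{sec:obtain}

Let \((G,\fS)\) be an infinite HHG. As \(\bP_U\) is \(G_U\)--invariant, we always have \(G_U\precsim\bP_U\). We call \(U\) \emph{cobounded} if also \(\bP_U\precsim G_U\). The structure has \emph{cobounded product regions} if every domain is cobounded.

\begin{lemma}[Local finiteness]\label{locfin}
A ball of \(G\) meets \(\bP_U\) for only finitely many cobounded \(U\).
\end{lemma}
\begin{proof}
Fix a cobounded \(U\). The elements \(g^{-1}\) for which \(g\bP_U\) meets the ball lie in a bounded neighbourhood of \(\bP_U\), hence in finitely many right cosets of \(G_U\). So there are finitely many such \(gU\). Now use cofiniteness.
\end{proof}

\begin{lemma}\label{active}
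Let \(U\in\fU\) and \(C\ge0\). Then
\[\{x\in G\mid d_U(x,y)\ge L_0\text{ for some }y\text{ with }d(x,y)\le C\}\precsim G_U.\]
Moreover, \(U^\perp\) has a model \(\bE_U\), and \(\bE_U\precsim G_U\).
\end{lemma}
\begin{proof}
For such \(x,y\) we have \(d_{x^{-1}U}(1,x^{-1}y)\ge L_0\). There are finitely many possibilities for \(x^{-1}y\), and hence for \(x^{-1}U\), by (S2). This is the first claim.

Fix \(x,x'\in\bP_U\) with \(d_U(x,x')\) large. For \(y\in G\), Lemma \ref{splice} gives points \(z_y,z'_y\) that agree with \(y\) on \(U^\perp\), and with \(x,x'\) respectively off \(U^\perp\). The set \(\bE_U=\{z_y\mid y\in G\}\) has the projections required of a model. It is HQC because a point \(y\) whose projections are close to those of \(\bE_U\) is close to \(z_y\), by uniqueness. Uniqueness also bounds \(d(z_y,z_y')\) independently of \(y\), while \(d_U(z_y,z'_y)\ge L_0\). So the first claim applies.
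\end{proof}

\begin{lemma}\label{cobounded}
Let \(U\in\fS\), and let \(Y,Y'\precsim G_U\) be HQC. Suppose that \(\pi_V(Y)\approx CV\) for \(V\nest U\), and \(\pi_V(Y')\approx CV\) for \(V\perp U\). Then \(U\) is cobounded. If \(U\in\fU\), one can always take \(Y'=\bE_U\).
\end{lemma}
\begin{proof}
Let \(x\in\bP_U\), and choose \(g\in G_U\) near \(\g_Y(x)\). Then \(x\) and \(g\) agree on the domains nested in \(U\). They also agree wherever \(\rho^U_W\) is defined, since both are near \(\bP_U\). So \(g^{-1}x\) agrees with \(1\) on all domains not orthogonal to \(U\), and therefore all its projections are near those of \(Y'\). Thus \(g^{-1}x\) is near \(Y'\), and hence near \(G_U\). All bounds are independent of \(x\).
\end{proof}

For finite \(\U\subseteq\fU\), put \(G_{(\U)}=\bigcap_{U\in\U}G_U\), with \(G_{(\emptyset)}=G\).

\begin{lemma}\label{tops}
If \(K\le G_{(\U)}\), then the maximal elements of \(\supp K\cap\U^\perp\) are eyries of \(K\).
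\end{lemma}
\begin{proof}
Let \(V\in\supp K\cap\U^\perp\) be nested in the eyrie \(T\), and let \(U\in\U\). Since \(K\precsim\bP_U\), either \(T\nest U\) or \(T\perp U\). The first is impossible, as \(V\perp U\). So \(T\in\U^\perp\), and \(T=V\) if \(V\) is maximal.
\end{proof}

\begin{prop}\label{L0}
The set \(\fL_0=\{\U^\perp\mid\U\subseteq\fU\}\) is a \(G\)--invariant factor system with finitely many orbits. Each of its elements is \(\U^\perp\) for a finite \(\U\), and then its models \(F\) satisfy \(F\precsim G_{(\U)}\).
\end{prop}
\begin{proof}
If \(Y,Y'\) are models for \(\cO,\cO'\subseteq\fU\), then \(\g_Y(Y')\) is a model for \(\cO\cap\cO'\). Starting from \(G\) and the sets \(\bE_U\), we find for each finite \(\U\) a model \(F\) for \(\U^\perp\), with constants depending only on \(|\U|\). We have \(F\precsim\bE_U\precsim G_U\) for each \(U\in\U\), so \(F\precsim G_{(\U)}\).

In particular, \(\U^\perp\subseteq\supp G_{(\U)}\). By Lemma \ref{tops}, the maximal elements of \(\U^\perp\) form a pairwise orthogonal set \(\mathcal T\). This set determines \(\U^\perp\), which is closed under nesting in \(\fU\). So Lemma \ref{chains} bounds the length of chains of sets \(\U^\perp\) with \(\U\) finite.

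Given an arbitrary \(\U\), select elements of it one at a time, for as long as the orthogonal complement of the selection can be made smaller. This stops after boundedly many steps. So \(\U^\perp=\U_0^\perp\) for some \(\U_0\) of uniformly bounded size. This proves (F1) and (F4). Conditions (F2) and (F3) are immediate, the meet being intersection.

Let \(\U\) be finite and \(T\in\mathcal T\). By Theorem \ref{eyries}, a finite-index subgroup of \(G_{(\U)}\) fixes \(T\). Hence \(F\precsim G_T\), and \(T\) is cobounded by Lemma \ref{cobounded}. By partial realization, the regions \(\bP_T\), for \(T\in\mathcal T\), have a common point. Translating it to \(1\) and using Lemma \ref{locfin}, we see that there are finitely many orbits of sets \(\mathcal T\), and hence of elements of \(\fL_0\).
\end{proof}

\begin{thm}\label{thm:regular}
Every HHG has an HHG structure with the same coarse median that has cobounded product regions, wedges and clean containers.
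\end{thm}
\begin{proof}
For a finite group, use a single domain. Otherwise apply Theorem \ref{thm:fs} to \(\fL_0\). For \(a\in\fL_0\) we have \(a^{\perp\perp}=a\), so \(G_a=G_{a^\perp}\). Proposition \ref{L0} therefore gives \(F_a\precsim G_a\) and \(F_{a^\perp}\precsim G_a\). Now apply Lemma \ref{cobounded} to these two sets in the new structure.
\end{proof}

\section{Groups with hierarchically quasiconvex subgroups}\label{sec:groups}

\subsection{Gates between cosets}

Let \((G,\fS)\) be an infinite HHG. For \(Y\subseteq G\), let \(\Lambda_U(Y)\subseteq\partial CU\) be the limit set of \(\pi_U(Y)\). The conjugate \(gHg^{-1}\) is at finite Hausdorff distance from \(gH\). So it has the same limit sets as \(gH\), and it is HQC if \(H\) is.

\begin{lemma}\label{intersect}
Let \(H,K\) be HQC subgroups. Then \(H\cap K\) is at finite Hausdorff distance from \(\g_H(K)\). It is HQC, and \(\Lambda_V(H\cap K)=\Lambda_V(H)\cap\Lambda_V(K)\) for all \(V\).
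\end{lemma}
\begin{proof}
The sets \(\pi_V(H)\) and \(\pi_V(K)\) intersect. By (H2), every projection of \(\g_H(K)\) lies near that of \(K\). So \(\g_H(K)\precsim K\), and hence \(\g_H(K)\precsim H\cap K\). The reverse inclusion holds because \(\g_H\) moves points of \(H\) a bounded amount. Finally, a quasigeodesic ray from \(\pi_V(1)\) to a common limit point stays near both projections, and hence near \(\pi_V(\g_H(K))\).
\end{proof}

\begin{prop}\label{necessary}
A subgroup \(H\) that is a factor of \((G,\fS)\) is gate-finite.
\end{prop}
\begin{proof}
The subgroup \(H\) is a model for a set \(\cO\subseteq\fU\) closed under nesting. So \(Y=\g_H(gH)\) is a model for \(\cO\cap g\cO\), with constants independent of \(g\). By Lemma \ref{intersect}, it is at finite Hausdorff distance from \(K=H\cap gHg^{-1}\). Hence \(\supp K=\cO\cap g\cO\), and this set is determined by the eyries of \(K\).

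Let \(T\) be an eyrie of \(K\). Then \(Y\precsim K\precsim G_T\), so \(T\) is cobounded by Lemma \ref{cobounded}. If \(\rho^T_W\) is defined, then \(W\notin\supp K\). So \(\pi_W(Y)\) is uniformly bounded, and it is near \(\rho^T_W\) by Lemma \ref{overlap}. Thus every point of \(Y\) is uniformly close to \(\bP_T\).

Pick \(h\in Y\subseteq H\). By Lemma \ref{locfin}, as \(g\) varies, \(h^{-1}Y\) is a model for one of finitely many profiles. These models have uniform constants and contain \(1\), so two of them with the same profile are uniformly Hausdorff close. Choose one for each profile that occurs. It is at finite Hausdorff distance from a subgroup \(h^{-1}Kh\le H\), and these subgroups are the required \(K_j\).
\end{proof}

\subsection{Limit sets}

\begin{convention}
From here to the end of Proposition \ref{construct}, every \(U\in\fU\) is assumed cobounded. So \(G_U\) is HQC and acts coboundedly on \(CU\).
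\end{convention}

For \(\lambda\subsetneq\partial CU\), let \(\hull\lambda\) be the union of the \((1,20E)\)--quasigeodesic lines with both endpoints in \(\lambda\). Put \(\hull\partial CU=CU\). Recall that if a group acts on a hyperbolic space with an unbounded quasiconvex orbit, then it contains a loxodromic element \cite[Section 3]{CCMT}. In particular, such an orbit in \(CU\) is at finite Hausdorff distance from the hull of its limit set.

\begin{lemma}\label{subgroup}
Let \(K\) be an HQC subgroup.
\begin{enumerate}
\item For each \(U\in\fU\), the Hausdorff distance between \(\pi_V(K)\) and \(\pi_V(K_U)\) is bounded over all \(V\nest U\).
\item The set \(\supp K\) is a finite union of \(K\)--orbits, and \(K\) is a model for the profile \([K]=(\hull\Lambda_V(K))_{V\in\fU}\).
\item If \(K'\) is an HQC subgroup and \(\emptyset\ne\Lambda_U(K)\subseteq\Lambda_U(K')\), then \(\Lambda_V(K)\subseteq\Lambda_V(K')\) for all \(V\nest U\).
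\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Lemma \ref{intersect} to \(K\) and \(G_U\), and use (S6).

(2) Suppose \(\diam\pi_U(K)\) is large. Then \(d(\pi_W(K),\pi_W(\bP_U))\) is uniformly bounded for all \(W\): use Lemma \ref{overlap} if \(W\not\perp U\), and (S6) otherwise. By (H2) and (S5), \(\g_K(\bP_U)\) lies near \(\bP_U\). So \(\bP_U\) passes near \(K\), and by Lemma \ref{locfin} there are finitely many \(K\)--orbits of such \(U\).

It follows that the bounded projections of \(K\) are uniformly bounded. For \(U\in\supp K\), part (1) shows that \(\pi_U(K)\) is at finite Hausdorff distance from an unbounded quasiconvex orbit, and hence from \(\hull\Lambda_U(K)\). The bound is uniform because there are finitely many orbits.

(3) By (2), \(\pi_U(K)\subseteq N_s(\pi_U(K'))\) for some \(s\). Fix \(k\in K_U\) with \(d_U(1,k)\) much larger than \(s+E\). Let \(V\pnest U\) and \(x\in K_U\). One of \(x,xk\) projects far from \(\rho^V_U\). By bounded geodesic image, that point projects within \(E\) of \(\pi_V(K')\). Since \(d(x,xk)=d(1,k)\), we get \(\pi_V(K_U)\precsim\pi_V(K')\). Now use (1).
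\end{proof}

\begin{Def}[Discrete limit set]
For \(U\in\fU\) and \(R\geq0\), put
\begin{align*}
B_U(R)&=\{g\in G_U\mid d_V(1,g)\le R\text{ for all }V\nest U\},\\
D_U(R)&=\{x\in G\mid d_V(1,x)\le R\text{ for all }V\in\fU-U^\perp\}.
\end{align*}
A \emph{limit set} is a nonempty set \(\lambda=\Lambda_U(K)\), where \(K\) is an HQC subgroup. It is \emph{discrete} if \(\{g\lambda\mid g\in B_U(R)\}\) is finite for every \(R\).
\end{Def}

The sets \(B_U(R)\) exhaust \(G_U\), are closed under inversion, and satisfy \(B_U(R)B_U(R')\subseteq B_U(R+R')\). Also, \(g^{-1}B_{gU}(R)g\) lies in some \(B_U(R')\). So translates and nonempty finite intersections of discrete limit sets are discrete.

We have \(D_U(R)\precsim\bP_U\precsim G_U\), and hence \(D_U(R)\precsim B_U(R')\) for some \(R'\). Therefore
\begin{equation}\label{eq:discrete}
D_U(R)\precsim G_\lambda\qquad\text{for every discrete }\lambda\subseteq\partial CU.
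\end{equation}

\begin{prop}\label{discrete}
All limit sets of a gate-finite HQC subgroup \(H\) are discrete.
\end{prop}
\begin{proof}
Let \(\lambda=\Lambda_U(H)\), and suppose that \(g_i\in B_U(R)\) give pairwise distinct sets \(g_i\lambda\).

\emph{Step 1: elements that are almost trivial on \(CU\).} For \(x\in G_U\), Lemma \ref{splice} gives a point \(\phi(x)\) agreeing with \(x\) off \(U^\perp\) and with \(1\) on \(U^\perp\). By uniqueness, \(\phi(B_U(t))\) is finite for each \(t\). There is also a constant \(C\) such that \(\phi(x)=\phi(y)\) implies \(d_U(x,y)\le C\).

By a diagonal argument, we may assume that \(\phi(g_ik)\) is eventually constant for each \(k\in G_U\). Put \(f_i=g_i^{-1}g_{i+1}\in B_U(2R)\). Then \(f_i\lambda\neq\lambda\), and for each \(k\) we eventually have \(d_U(k,f_ik)\le C\). Applying this to a finite subset of \(B_U(t)\) with the same image under \(\phi\), we obtain
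\begin{equation}\label{eq:small}
d_U(k,f_i^{\pm1}k)\le3C\qquad\text{for all }k\in B_U(t)\text{ and }i\ge i(t).
\end{equation}

\emph{Step 2: their gates.} Put \(Y_i=\g_H(f_iH)\). The points \(\g_H(f_i)\in Y_i\) all lie in one set \(H\cap D_U(R_1)\), and this set is \(\precsim H_U\). So they are at bounded distance from elements \(k_i\in H_U\cap B_U(R_2)\), for some \(R_2\). Thus the sets \(k_i^{-1}Y_i\) all meet one ball. Only finitely many cosets of the subgroups \(K_j\) in the definition of gate-finiteness meet any given ball. Hence there are a coset \(Z\) and an infinite set \(I\) such that \(k_i^{-1}Y_i\approx Z\) for \(i\in I\).

Fix \(k\in H_U\). The elements \(k_ik\in H\) lie in one \(B_U(t)\). By \eqref{eq:small}, for large \(i\) the set \(\pi_U(k_ik)\) is within \(3C\) of \(\pi_U(f_iH)\), and hence near \(\pi_U(Y_i)\). So \(\pi_U(k)\) is near \(\pi_U(Z)\), with a bound independent of \(k\). By Lemmas \ref{subgroup}(1) and \ref{intersect}, for \(i\in I\) we get
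\[\lambda\subseteq\Lambda_U(Z)=k_i^{-1}(\lambda\cap f_i\lambda).\]
As \(k_i\) fixes \(\lambda\), this says that \(\lambda\subseteq f_i\lambda\).

Repeating Step 2 for the elements \(f_i^{-1}\), with \(i\in I\), gives \(\lambda\subseteq f_i^{-1}\lambda\) for some \(i\in I\). Then \(f_i\lambda=\lambda\), a contradiction.
\end{proof}

The next lemma plays the part that finite height plays in \cite{SprI}.

\begin{lemma}\label{finite}
Let \(\M\) be a \(G\)--invariant set of discrete limit sets, with finitely many orbits. For each \(s\) there are \(L\) and a finite set \(\M'\subseteq\M\) such that each of the following families has a translate contained in \(\M'\):
\begin{enumerate}
\item any family of members of \(\M\), in a single \(\partial CU\), whose hulls all pass within \(s\) of three points \(p_1,p_2,p_3\) that are pairwise at least \(L\) apart;
\item any family of members \(\mu_i\subseteq\partial CU_i\) of \(\M\) with the \(U_i\) pairwise orthogonal.
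\end{enumerate}
\end{lemma}
\begin{proof}
Choose orbit representatives \(\lambda_j=\Lambda_{W_j}(K_j)\). By Lemmas \ref{intersect} and \ref{subgroup}(1), we may assume \(K_j\le G_{W_j}\), so that \(K_j\) fixes \(\lambda_j\).

It suffices to find a point \(x\) with the following property: each member \(\lambda\subseteq\partial CU\) of the family equals \(h\lambda_j\) for some \(j\) and some \(h\) agreeing with \(x\) off \(U^\perp\). Indeed, then \(h^{-1}x\in D_{W_j}(R)\) for a uniform \(R\). By \eqref{eq:discrete}, \(x^{-1}\lambda=(h^{-1}x)^{-1}\lambda_j\) belongs to a fixed finite set.

(1) Choose \(x_i\in\bP_U\) projecting near \(p_i\), and put \(x=m(x_1,x_2,x_3)\). Let \(\lambda=g\lambda_j\) be in the family, and put \(Y=gK_j\), so that \(\pi_U(Y)\approx\hull\lambda\). We claim that \(\pi_V(x)\) is near \(\pi_V(Y)\) for all \(V\not\perp U\).

For \(V=U\) this follows from quasiconvexity. If \(\rho^U_V\) is defined, both are near it. Let \(V\pnest U\). If \(L\) is large, at least two of the \(p_i\) are far from \(\rho^V_U\). For these, \(\pi_V(x_i)\) is near \(\pi_V(Y)\) by bounded geodesic image. So \(\pi_V(x)\) is too, by quasiconvexity. This proves the claim, and we take \(h=\g_Y(x)\).

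(2) Write \(\mu_i=h_i\lambda_{j(i)}\). Each \(h_i\) is near \(\bP_{U_i}\), so Lemma \ref{splice}, with \(\U_i=\{U_i\}\), provides \(x\).
\end{proof}

\subsection{Constructing the factor system}

\begin{prop}\label{construct}
Let \(\F\) be a finite family of HQC subgroups whose limit sets are all discrete. Then there is a \(G\)--invariant factor system, with finitely many orbits, that contains \([H]\) for each \(H\in\F\). The resulting HHG structure has cobounded product regions.
\end{prop}
\begin{proof}
Let \(\mathcal K\) consist of \(G\) and all finite intersections of conjugates of members of \(\F\). For \(K\in\mathcal K\) and \(\cO\in\fL_0\), let \([K,\cO]\) be the profile that equals \([K]\) on \(\cO\) and is empty elsewhere. Let \(\fL\) be the set of these profiles. It is \(G\)--invariant, and it contains each \([H]\). It contains each \(\cO=[G,\cO]\), so (F2) holds. Inclusion of hulls is equivalent to inclusion of limit sets. So, by Lemma \ref{intersect}, it has meets
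\[[K,\cO]\wedge[K',\cO']=[K\cap K',\cO\cap\cO'].\]

\emph{Limit sets.} Let \(\M_0\) be the set of translates of limit sets of members of \(\F\cup\{G\}\), and let \(\M\) be the set of limit sets of members of \(\mathcal K\). All of these are discrete. By Lemma \ref{subgroup}(2), \(\M_0\) has finitely many orbits. Each \(\lambda\in\M\) is the intersection of a family in \(\M_0\), and the hulls of this family all contain the unbounded set \(\hull\lambda\). So Lemma \ref{finite}(1) shows that \(\M\) has finitely many orbits.

We now apply Lemma \ref{finite}(1) to \(\M\) itself. First, it bounds the number of members of \(\M\) that contain a given member. Second, together with (H2), it shows that there are finitely many orbits of pairs \(\lambda,\mu\in\M\) with \(p_{\hull\lambda}(\hull\mu)\) of large diameter. For any one pair, Lemmas \ref{intersect} and \ref{subgroup}(2) show that this projection is bounded or at finite Hausdorff distance from \(\hull(\lambda\cap\mu)\). Taking the largest constant over finitely many pairs gives (F3).

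\emph{Models.} Let \(a=[K,\U^\perp]\) with \(\U\) finite, and let \(F\) be a model for \(\U^\perp\). By Lemma \ref{subgroup}(2), \(F_a=\g_K(F)\) is a model for \(a\). We have \(F_a\subseteq K\) and \(F_a\precsim F\precsim G_{(\U)}\). So \(F_a\precsim J\), where \(J=K\cap G_{(\U)}\). It follows that \(\supp a=\supp J\cap\U^\perp\). By Lemma \ref{tops}, the maximal elements \(U_1,\dots,U_k\) of \(\supp a\) are pairwise orthogonal.

\emph{Orbits and chains.} Put \(\lambda_i=\Lambda_{U_i}(K)\). The set \(\{\lambda_1,\dots,\lambda_k\}\) determines \(a\). Indeed, if \(V\nest U_i\) then \(a_V=\hull\Lambda_V(K)\), which depends only on \(\lambda_i\) by Lemma \ref{subgroup}(3). All other \(a_V\) are empty.

By Lemma \ref{finite}(2), \(\fL\) therefore has finitely many orbits. Translating the models of orbit representatives gives (F1). Along a chain in \(\fL\), the set \(\{U_i\}\) changes boundedly many times, by Lemma \ref{chains}. While it stays the same, each step enlarges some \(\lambda_i\), and this too can happen only boundedly many times. So (F4) holds.

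\emph{Product regions.} Let \(a\neq0\). The group \(J\) fixes \(a\), so \(F_a\precsim G_a\). A model for \(a^\perp\) lies in \(D_{U_i}(R)\) for some \(R\) and all \(i\). So \eqref{eq:discrete} gives \(F_{a^\perp}\precsim\bigcap_iG_{\lambda_i}\le G_a\). Now apply Lemma \ref{cobounded} in the new structure.
\end{proof}

\begin{thm}\label{thm:main}
Let \((G,\fS)\) be any HHG and let \(\F\) be a finite family of infinite subgroups. The following are equivalent.
\begin{enumerate}
\item There is an HHG structure \(\fT\) on \(G\), with the same coarse median as \(\fS\), in which every member of \(\F\) is a factor.
\item Every member of \(\F\) is HQC and gate-finite.
\end{enumerate}
If every unbounded domain of \(\fS\) is cobounded, they are also equivalent to:
\begin{enumerate}
\item[3.] Every member of \(\F\) is HQC and all its limit sets are discrete.
\end{enumerate}
When these conditions hold, \(\fT\) can be chosen with cobounded product regions, wedges and clean containers. Moreover, it can be chosen so that each \(H\in\F\) fixes its domain and acts cofinitely on the domains nested in it.
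\end{thm}
\begin{proof}
We may assume that \(G\) is infinite. Conditions (1) and (2) depend only on the coarse median. So (1) implies (2), by Proposition \ref{necessary} applied to \(\fT\). For the same reason, Theorem \ref{thm:regular} lets us assume that every unbounded domain of \(\fS\) is cobounded. Then (2) implies (3) by Proposition \ref{discrete}.

Assume (3), and let \(\fT\) be given by Proposition \ref{construct} and Theorem \ref{thm:fs}. Each \(H\in\F\) is an unbounded model for \([H]\). So \([H]\ne0\), and \(H\) is a factor with domain \([H]\), which it fixes. If \(0\ne c\le[H]\), then Lemmas \ref{rho} and \ref{cone} show that \(\g_{[H]}(F_c)\) lies near the new product region \(\bP_c\). So \(\bP_c\) passes uniformly close to \(H\). By Lemma \ref{locfin}, there are finitely many \(H\)--orbits of such \(c\).
\end{proof}

Note that \(g[H]=g'[H]\) exactly when \(gH\) and \(g'H\) are at finite Hausdorff distance. So, as in \cite{SprI}, the index set contains the cosets of the members of \(\F\), taken up to finite Hausdorff distance.

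\begin{corollary}\label{cor:examples}
The conditions of Theorem \ref{thm:main} hold for Morse subgroups of any HHG. They hold for HQC subgroups of mapping class groups and of virtually compact special groups, with their standard structures.
\end{corollary}
\begin{proof}
In each case we check condition (3).

\emph{Morse subgroups.} By Theorem \ref{thm:regular}, we may assume that product regions are cobounded. By \cite[Section 6]{RST}, a Morse subgroup \(H\) is HQC, and if \(\pi_U(H)\) is unbounded and \(V\perp U\), then \(\pi_V(H)\) is coarsely dense in \(CV\). Let \(U\in\supp H\). If \(U^\perp=\emptyset\), then each \(B_U(R)\) is finite by uniqueness. Otherwise, applying the quoted property twice gives \(\Lambda_U(H)=\partial CU\), which \(G_U\) preserves.

\emph{Mapping class groups.} The unbounded domains are connected subsurfaces \cite[Section 11]{HHSII}. The region \(\bP_U\) coarsely consists of the markings containing \(\partial U\), and \(G_U\) acts coboundedly on these. If \(U\) is an annulus, then \(\partial CU\) has two points and there is nothing to prove. Otherwise \(G_U\) acts on \(CU\) through the mapping class group of the interior of \(U\). By the distance formula for that group \cite[Theorem 6.12]{MM}, \(B_U(R)\) has finite image in it. So every limit set is discrete.

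\emph{Virtually compact special groups.} Here \(G\) acts geometrically on a CAT(0) cube complex, and a finite-index subgroup \(G_0\) acts freely with special quotient. The structure comes from an invariant cubical factor system \cite{HHSI,HS}. A domain \(U\) is the parallelism class of a convex subcomplex \(F\). The system is locally finite, so the stabilizer of \(F\) is cocompact on \(F\). By Lemma \ref{cobounded}, unbounded domains are cobounded.

The group \(G_U\) acts on \(F\) by translating and then projecting back, and its action on \(CU\) factors through this action. Suppose that an element of \(G_0\cap G_U\) fixes a vertex of \(F\). By specialness, distinct oriented edges leaving that vertex are dual to distinct oriented hyperplanes of the quotient. So the element fixes all these edges, and by connectedness it acts trivially on \(F\). By the distance formula, \(B_U(R)\) moves a base vertex of \(F\) a bounded amount. Hence it induces only finitely many automorphisms of \(F\), and every limit set is discrete.
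\end{proof}

\section{Anti-tori}\label{sec:anti}

Let \(Q\) act freely and cocompactly on a product \(T_1\times T_2\) of locally finite trees, preserving the factors. Let \(o=(v_0,w_0)\) be a vertex. Elements \(\alpha,\beta\in Q\) form an \emph{anti-torus} if they translate along lines \(\ell\times\{w_0\}\) and \(\{v_0\}\times\ell'\) through \(o\), and no nonzero powers of them commute. Examples are given in \cite{Wise,JW}.

No nonzero power of \(\beta\) preserves \(\ell\subseteq T_1\). Otherwise, since \(\beta\) fixes \(v_0\), some \(\beta^j\neq1\) would fix \(\ell\) pointwise. The elements \(\alpha^{-n}\beta^j\alpha^n\) would then all move \(o\) the same distance. Two of them would coincide, so a power of \(\alpha\) would commute with \(\beta^j\).

We use the following fact from \cite[Section 6]{DHS} and \cite[Theorem 3.1]{DHScorr}. If \(g\) is an infinite-order element of an HHG, then \(\supp\langle g\rangle\) is a nonempty pairwise orthogonal set, and a power of \(g\) fixes each of its elements and acts loxodromically on the corresponding spaces.

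\begin{prop}\label{obstruction}
Let \(G\) be an HHG that contains \(Q\) as a subgroup, and let \(U\in\supp\langle\alpha\rangle\). Then some element of \(G_U\) does not commensurate \(\langle\alpha\rangle\).
\end{prop}
\begin{proof}
Choose \(k\) such that \(\alpha^k\) fixes \(U\) and has stable translation length \(\tau>L_0\) on \(CU\). Let \(w\) be a vertex of \(T_2\). Choose \(x_n\in Q\) with \(x_no\) uniformly close to \((\alpha^{kn}v_0,w)\). The elements \(x_n^{-1}x_{n+1}\) lie in a finite set independent of \(w\). The elements \(\alpha^{-kn}x_n\) lie in a finite set that may depend on \(w\). So \(d_U(x_0,x_n)/n\to\tau\), and \(d_U(x_n,x_{n+1})\ge L_0\) for some \(n=n(w)\).

By Lemma \ref{active}, the elements \(x_{n(w)}\) lie in finitely many right cosets of \(G_U\), and hence of \(Q\cap G_U\). So for each \(w\) there is \(y_w\in Q\cap G_U\) with \(y_wo\) uniformly close to \(\ell\times\{w\}\).

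Suppose that \(G_U\) commensurates \(\langle\alpha\rangle\). Then each \(y_w\) lies in the stabilizer \(Q_\ell\) of \(\ell\), and \(y_w\langle\alpha\rangle o\) is uniformly Hausdorff close to \(\ell\times\{w\}\). Hence \(Q_\ell\,o\) is coarsely dense in \(\ell\times T_2\), which contains \(\langle\beta\rangle o\). So \(\langle\beta\rangle\precsim Q_\ell\), and a nonzero power of \(\beta\) preserves \(\ell\). This is a contradiction.
\end{proof}

\begin{thm}\label{thm:antitorus}
\leavevmode
\begin{enumerate}
\item The subgroup \(\langle\alpha\rangle\) is HQC in the product structure on \(Q\), but is not a factor of any HHG structure on \(Q\).
\item The group \(\Gamma=\langle Q,t\mid t\alpha t^{-1}=\alpha\rangle\) acts freely and cocompactly on a CAT(0) square complex, but is not an HHG.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The subgroup acts cocompactly on \(\ell\times\{w_0\}\), so it is HQC in the product structure. Suppose it is a factor of some structure. Then it is a model for \(\supp\langle\alpha\rangle\). If this set contained two domains \(U\perp V\), then partial realization and the gate would give powers \(\alpha^n\) with \(d_U(1,\alpha^n)\) arbitrarily large and \(d_V(1,\alpha^n)\) bounded. This is impossible, as a power of \(\alpha\) is loxodromic on \(CV\).

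So \(\langle\alpha\rangle\) is a model for a singleton \(\{U\}\). For \(g\in Q_U\), the coset \(g\langle\alpha\rangle\) is another model for \(\{U\}\), so it is at finite Hausdorff distance from \(\langle\alpha\rangle\). Thus \(Q_U\) commensurates \(\langle\alpha\rangle\), contradicting Proposition \ref{obstruction}.

(2) As in \cite{She}, glue both boundary circles of an annulus to \((T_1\times T_2)/Q\) along the closed geodesic representing \(\alpha\). The result is a compact nonpositively curved square complex with fundamental group \(\Gamma\).

Suppose \(\Gamma\) is an HHG. By Theorem \ref{thm:regular}, we may assume that its product regions are cobounded. Let \(U\in\supp\langle\alpha\rangle\). The group \(\langle\alpha,t\rangle\cong\mathbb Z^2\) permutes \(\supp\langle\alpha\rangle\), so a finite-index subgroup \(A\) fixes \(U\). Let \(z\in A\) be a power of \(\alpha\) that is loxodromic on \(CU\).

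\emph{The set \(U^\perp\) is nonempty.} The group \(A\) fixes both endpoints of \(z\) in \(\partial CU\). So there is \(C\) such that every coset of \(\langle z\rangle\) in \(A\) contains an element \(c\) with \(d_U(1,c)\le C\). Fix \(n\) with \(d_U(1,z^n)\) much larger than \(C+E\). As \(c\) commutes with \(z\), we also have \(d_U(z^n,cz^n)\le C\). So for each \(V\pnest U\), bounded geodesic image gives \(d_V(1,c)\le E\) or \(d_V(z^n,cz^n)\le E\). In either case \(d_V(1,c)\) is bounded independently of \(c\) and \(V\). Hence these elements \(c\) lie in a single \(B_U(R)\). There are infinitely many of them, so \(U^\perp\ne\emptyset\) by uniqueness.

Since \(U\) is cobounded, (S6) now shows that \(\Gamma_U\) is finitely generated and quasi-isometric to a product of two unbounded geodesic spaces. So it has no Morse element of infinite order. In particular it is not virtually cyclic, and by \cite{Sisto} it is not acylindrically hyperbolic.

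\emph{The action on the tree.} Consider the Bass--Serre tree of \(\Gamma=Q*_{\langle\alpha\rangle}\langle\alpha,t\rangle\), and let \(v\) be the vertex fixed by \(\langle\alpha,t\rangle\). Every edge at \(v\) has stabilizer \(\langle\alpha\rangle\). So \(A\) fixes \(v\), but no other vertex and no end.

By Proposition \ref{obstruction}, there is \(g\in\Gamma_U\) with \(\langle\alpha\rangle\cap g\langle\alpha\rangle g^{-1}=1\). Then \(gv\ne v\), and the segment from \(v\) to \(gv\) has trivial pointwise stabilizer. Every \(\Gamma_U\)--invariant subtree contains a vertex fixed by \(A\), so it contains \(v\). Thus \(\Gamma_U\) acts minimally on the convex hull of \(\Gamma_Uv\), and it fixes no end.

By \cite[Theorem 2.1]{MO}, a group that acts minimally on a tree, fixes no end, and has two vertices with finite common stabilizer is virtually cyclic or acylindrically hyperbolic. We have seen that \(\Gamma_U\) is neither, so \(\Gamma\) is not an HHG.
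\end{proof}

\end{document}
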